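\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spg}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Square-free values of relative invariants]{On the distribution of square-free values of symmetric determinants and other relative invariants}
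\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a geometric criterion for a relative invariant of a reductive group to take square-free values with the conjectured density, and obtain a power-saving error term. The criterion needs neither finite stabilisers nor a count of integral orbits, and we show that it holds for the basic invariant of every irreducible prehomogeneous vector space over $\QQ$. Among the applications is the density of symmetric integer matrices with square-free determinant, a problem left open by Kovaleva.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are independent uniform integers between $1$ and $H$. For a fixed prime $p$, the law of $X$ over $\ZZ_p$ tends to the Haar measure as $H\to\infty$. Kovaleva \cite{Kov} computed the measure of every $\GL_n(\ZZ_p)$-equivalence class for odd $p$. With the notation
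\[
\pi_n=\prod_{i=1}^n(1-p^{-i})\,,\qquad \beta_n=\prod_{i=1}^{\lfloor n/2\rfloor}(1-p^{-2i})\,,
\]
her formula gives the limiting probability
\begin{equation}\label{localsym}
\PP\{p^2\nmid\det X\}=\frac{\pi_n}{\beta_n}+\frac{\pi_n}{p\,\beta_{n-1}}\,.
\end{equation}

Imposing this condition at all primes at once is an instance of a well-known problem. Let $f\in\ZZ[x_1,\ldots,x_N]$ have no repeated factors, and let $\rho_f(q)$ be the proportion of $x$ mod $q^2$ with $q^2\mid f(x)$. It is conjectured that $f$ takes square-free values with density $\prod_p(1-\rho_f(p))$. The difficulty is that on a box of side $H$ a polynomial of degree $d$ may be divisible by $p^2$ for $p$ as large as $H^{d/2}$, far beyond the range where the box is equidistributed mod $p^2$.

The conjecture is known in small degree; see Hooley \cite{Hoo} for cubics in one variable, Greaves \cite{Gre} for binary forms of degree at most six, and the recent preprint \cite{Ope} for quartics in one variable. Destagnol and Sofos \cite{DS} treat polynomials whose singular locus has codimension exponentially large in $d$. Granville \cite{Gra} and Poonen \cite{Poo} deduce versions of the general statement from the $abc$ conjecture.

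When the degree is comparable to the number of variables, the main tool is symmetry. Bhargava \cite{Bha}, extending an idea of Davenport and Heilbronn \cite{DH}, proved the conjecture for the discriminants of three prehomogeneous spaces and of four spaces of genus one models. Bhargava, Shankar, and Wang \cite{BSW} treated discriminants of polynomials. The axioms in \cite[\S2]{Bha} ask for finite generic stabilisers and for an asymptotic count of integral orbits, which is established separately for each representation. The stabiliser of a symmetric matrix is an orthogonal group, and the singular locus of the determinant has codimension three, so these results do not cover $\det X$ for general $n$. Kovaleva used Ekedahl's sieve \cite{Eke} to find the probability that the minors of a given size less than $n$ have square-free greatest common divisor, and recorded the case of the determinant as open.

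In this paper we show that a single condition on the generic zero of an invariant suffices. Let $G\subseteq\GL_N$ be a connected reductive group over $\QQ$, acting on affine $N$-space $V$. Let $f\in\ZZ[x_1,\ldots,x_N]$ be irreducible over $\QQ$ and a relative invariant, so that $f(gx)=\chi(g)f(x)$ for a character $\chi$. Let $D$ be the hypersurface $f=0$, and let $\eta\in V(\QQ(D))$ be its generic point. We call $f$ \emph{admissible} for $G$ if there is a cocharacter $\lambda\colon\Gm\to G$ such that
\begin{equation}\label{adm}
\lambda(t)\eta=\eta\,,\qquad \chi(\lambda(t))=t^2\,.
\end{equation}
Here $\lambda$ must be defined over $\QQ(D)$, or over a regular extension of it, that is, one in which $\QQ(D)$ is algebraically closed. For example, a generic singular symmetric matrix has zero last row and column in a suitable basis, and rescaling the last basis vector satisfies \eqref{adm}.

Our first result is that admissible invariants satisfy the conjecture.

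\begin{thm}\label{main}
Let $f$ be a product of pairwise non-proportional admissible relative invariants of $G$, and let $\mathcal B\subset\RR^N$ be a fixed bounded box. Then for $H\ge1$ and every $\varepsilon>0$
\[
\#\{x\in\ZZ^N\cap H\mathcal B:\ f(x)\text{ is square-free}\}
=\vol(\mathcal B)\,H^N\prod_p\big(1-\rho_f(p)\big)+O\big(H^{N-1/2+\varepsilon}\big)\,.
\]
The product is positive unless some $p^2$ divides all values of $f$.
\end{thm}

\begin{cor}\label{symcor}
For every $n\ge1$, the proportion of symmetric $n\times n$ integer matrices with entries between $1$ and $H$ and square-free determinant is
\[
\prod_p\left(\frac{\pi_n}{\beta_n}+\frac{\pi_n}{p\,\beta_{n-1}}\right)+O_{n,\varepsilon}\big(H^{-1/2+\varepsilon}\big)\,.
\]
As $n\to\infty$ the product tends to $\big(\zeta(2)\zeta(3)\zeta(5)\zeta(7)\cdots\big)^{-1}\approx0.4824$.
\end{cor}

Theorem \ref{main} rests on the following estimate. It has the order of magnitude predicted by the local densities, and it holds for each individual modulus, however large.

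\begin{thm}\label{uniform}
Let $f$ be as in Theorem \ref{main}. There are a proper closed subvariety $Z\subset V$ and a closed subscheme $Y\subset V_\ZZ$ with $Y_\QQ$ of codimension at least two, such that for all square-free $q$ and all $H\ge1$
\[
\#\{x\in\ZZ^N\setminus Z:\ |x|\le H,\ q^2\mid f(x),\ x\bmod p\notin Y(\FF_p)\text{ for all }p\mid q\}\ll_\varepsilon H^Nq^{-2+\varepsilon}\,.
\]
\end{thm}

As in \cite{DH,Bha}, the proof removes a factor $p^2$ from $f(x)$ by a group element, here $\lambda(p)^{-1}$. When the stabiliser is infinite, many orbits may be sent to the same one, and there may be no finite count of orbits to appeal to. We therefore work with the average number of points in a box over a truncated space of lattices. Hensel's lemma determines how this average changes under $\lambda(p)^{-1}$. The average itself is bounded by the volume, up to logarithms, in every representation. This bound comes from comparing weights with roots, a device familiar from cusp estimates in arithmetic statistics; for prehomogeneous spaces, compare the convergence theorems of Saito \cite{Sai} and of Finis and Lapid \cite{FL}.

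Our second result verifies the criterion throughout the classification of Sato and Kimura \cite{SK}. By an irreducible prehomogeneous vector space we mean an absolutely irreducible representation of a connected group with a dense orbit. If it has non-constant relative invariants, they are the constant multiples of the powers of one irreducible polynomial, called the basic invariant.

\begin{thm}\label{pv}
The basic invariant $f\in\ZZ[x_1,\ldots,x_N]$ of any irreducible prehomogeneous vector space over $\QQ$ is admissible for some reductive group. In particular, it satisfies the asymptotic formula of Theorem \ref{main}.
\end{thm}

Thus the square-free conjecture holds whenever $f$ generates the ring of invariants of an absolutely irreducible representation of a semisimple group. The group need not be split. Besides the three prehomogeneous spaces of \cite{Bha}, this covers Pfaffians, reduced norms, the cubic invariant of $E_6$, the quartic invariant of $E_7$, and the invariants of trivectors in seven and eight variables. Through castling transforms it also covers infinitely many absolutely irreducible forms whose degree equals their number of variables.

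The last section contains the proof of Theorem \ref{pv} and some further applications. These include an invariant of a representation with no dense orbit, the semi-invariants of Dynkin quivers, and the probability that a random integral lattice is maximal.

We add some context on the arithmetic of symmetric determinants. Kotsovolis and Woo \cite{KW} counted their prime values using equidistribution on level sets and Siegel's mass formula. The mass formula also underlies the work of Gamburd, Ghosh, Sarnak, and Whang \cite{GGSW} on ternary forms, and Tang \cite{Tan} bounds the number of symmetric matrices of given determinant in skew boxes. Our argument does not count points on level sets and uses no mass formula, which is why it applies uniformly. Condition \eqref{adm} is nevertheless a real restriction. For instance, it fails for discriminants of plane curves of high degree, where the generic zero has finite stabiliser.

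\section{Preliminaries}

Implied constants may depend on $G$, $f$, $\mathcal B$ and $\varepsilon$, and the letter $c$ denotes such a constant, not always the same one. We write $|x|$ for the Euclidean norm, $B$ for the unit ball, and $\g$ for the Lie algebra of $G$. A proper closed subvariety of $V$ contains $O(H^{N-1})$ integer points with $|x|\le H$.

We also write $G$ for the closure of $G$ in $\GL_N$ over $\ZZ$. For large $p$ it is a reductive group scheme over $\ZZ_p$. Put $K_p=G(\ZZ_p)$ and $K=\prod_pK_p$, and let $\nu_p$ be the Haar probability measure on $K_p$.

We begin with two standard counting lemmas. A variety over $\FF_p$ has \emph{bounded complexity} if it is the difference of two closed subsets of an affine space of dimension $O(1)$, each defined by $O(1)$ polynomials of degree $O(1)$.

\begin{lem}\label{hensel}
Let $\varphi=(\varphi_1,\ldots,\varphi_r)$ be polynomials of bounded degree on $G$ over $\ZZ_p$, and let $e_1,\ldots,e_r\ge1$. Let $S$ be an open subset, of bounded complexity, of the zero locus of $\varphi$ mod $p$. Suppose that $d\varphi$ is surjective at every point of $S$. Then for large $p$
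\[
\nu_p\{k\in K_p:\ k\bmod p\in S,\ p^{e_i}\mid\varphi_i(k)\text{ for all }i\}\ll p^{-e_1-\cdots-e_r}\,.
\]
The same holds with $\gg$ if $S(\FF_p)$ is non-empty.
\end{lem}

\begin{proof}
By Hensel's lemma, $\varphi$ is uniformly distributed in $(p\ZZ_p)^r$ on the residue class of each point of $S(\FF_p)$. Hence the measure equals $p^{r-\sum e_i}|S(\FF_p)|/|G(\FF_p)|$. The variety $S$ is smooth of dimension $\dim G-r$, so any component containing a rational point is geometrically irreducible. Both bounds now follow from the Lang--Weil estimates \cite{LW}.
\end{proof}

The second lemma is a quantitative form of Ekedahl's sieve; compare \cite[\S3.2]{Bha}.

\begin{lem}\label{ekedahl}
Let $Y\subset V_\ZZ$ be a closed subscheme with $Y_\QQ$ of codimension at least two, and let $H,Q\ge1$. The number of $x\in\ZZ^N$ with $|x|\le H$ that lie on $Y$ modulo some square-free $q>Q$ is $O_Y(H^{N+\varepsilon}/Q+H^{N-1+\varepsilon})$.
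\end{lem}

\begin{proof}
If $Y_\QQ$ is empty, then $q$ is bounded and the claim is trivial. Otherwise choose $F_1,F_2$ in the ideal of $Y$ that are coprime over $\QQ$. After a unimodular change of variables, $F_1$ has constant leading coefficient as a polynomial in $x_N$. The resultant $R(x_1,\ldots,x_{N-1})$ of $F_1$ and $F_2$ is a non-zero element of the ideal of $Y$. Points with $R=0$ contribute $O(H^{N-1})$. For any other choice of $x_1,\ldots,x_{N-1}$ there are $O(H^\varepsilon)$ divisors $q$ of $R$. For each of them $F_1\equiv0$ confines $x_N$ to $O(q^\varepsilon)$ classes mod $q$, and each class contributes $O(H/Q+1)$ values.
\end{proof}

Now we define the averages used in the proof. Let $\A$ be the ring of adeles of $\QQ$. Let $G(\A)^1$ consist of those $g=(g_\infty,g_{\rm f})\in G(\A)$ for which $|\psi(g)|_\A=1$ for all rational characters $\psi$. Then $G(\A)=A_G\times G(\A)^1$, where $A_G$ is the identity component of the real points of the maximal split central torus. The quotient $G(\A)^1/G(\QQ)$ has a finite invariant measure $dg$. Its point $g$ determines the lattice
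\[
L_g=\{g_\infty x:\ x\in\QQ^N,\ g_{\rm f}\,x\in\widehat\ZZ^N\}\subset\RR^N\,.
\]
For $\tau\ge2$ let $\mathcal X_\tau$ be the set of $g$ such that all non-zero vectors of $L_g$ have length at least $1/\tau$. This set is $K$-invariant.

Fix a maximal $\QQ$-split torus of $G$ and a minimal parabolic subgroup containing it. Write $\g=\mathfrak n^-\oplus\mathfrak p$, where $\mathfrak p$ is the Lie algebra of the parabolic and $\mathfrak n^-$ is the sum of the negative root spaces. Let $A^+$ be the set of $t\in G(\A)^1$ in the identity component of the real points of the torus such that $\alpha(t)\ge1$ for all positive roots $\alpha$. Put $\delta(t)=\prod_{\alpha>0}\alpha(t)$, with multiplicities. Reduction theory \cite{Bor} and integration over a Siegel set give a compact set $\mathcal C\subset G(\A)^1$ such that
\begin{equation}\label{reduction}
\int_{G(\A)^1/G(\QQ)}\phi(g)\,dg\ll\int_{A^+}\sup_{k\in\mathcal C}\phi(kt^{-1})\,\delta(t)^{-1}\,dt
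\end{equation}
for all measurable $\phi\ge0$, where $dt$ is a Haar measure.

There are finitely many subspaces $U\subseteq V$ that are sums of weight spaces of the torus. Let $Z$ be the union of the closures of those sets $G\cdot U$ that are not dense in $V$. This is a proper closed $G$-invariant subvariety. For $E\subseteq\A^N$ define
\[
M_\tau(E)=\int_{\mathcal X_\tau}\#\{x\in\QQ^N\setminus Z:\ gx\in E\}\,dg\,.
\]
Then $M_\tau$ is a $K$-invariant measure on $\A^N$. It is a truncated form of the mean values of Siegel and Weil.

\begin{prop}\label{mean}
For all $a\in A_G$, $R>0$ and $\tau\ge2$,
\[
M_\tau\big(aRB\times\widehat\ZZ^N\big)\ll R^N\det(a)\,(\log\tau)^N\,.
\]
\end{prop}

\begin{proof}
Choose a rational basis $v_1,\ldots,v_N$ of weight vectors, with weights $w_1,\ldots,w_N$. Since $\mathcal C$ is compact, we may scale it so that every $x\in\QQ^N$ with $k_{\rm f}\,x\in\widehat\ZZ^N$ for some $k\in\mathcal C$ has integer coordinates $x_i$.

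Let $g=kt^{-1}\in\mathcal X_\tau$. The lattice $L_g$ contains a bounded non-zero multiple of each $g_\infty v_i$, so $w_i(t)\ll\tau$. Also $\prod_iw_i(t)=1$, hence $|\log w_i(t)|\ll\log\tau$ for all $i$. The representation is faithful, so these $t$ form a set of measure $O((\log\tau)^N)$. By \eqref{reduction}, it is enough to show that the number of $x$ counted at $g$ is $O(\delta(t)R^N\det a)$.

Such an $x$ satisfies $|x_i|\le s_i$, where $s_i=cR\,w_i(at)$. It therefore lies in the span $U$ of the $v_i$ with $s_i\ge1$, and there are $O(\prod_{s_i\ge1}s_i)$ possibilities for it. As $x\notin Z$, we may assume that $G\cdot U$ is dense. By generic smoothness there is $u\in U$ with $\g u+U=V$. Since $t\in A^+$ we have $\mathfrak pU\subseteq U$, so the map
\[
\mathfrak n^-\longrightarrow V/U\,,\qquad \xi\longmapsto\xi u
\]
is surjective.

Write this map in a basis of root vectors, and pick a non-zero term in the expansion of a non-zero maximal minor. The term assigns distinct root vectors to the indices $i$ with $s_i<1$. If the root assigned to $i$ is $\alpha_i$, then $w_i=\alpha_iw_j$ for some $j$ with $s_j\ge1$. Since $a$ is central, $s_i=\alpha_i(t)s_j\ge\alpha_i(t)$. Every negative root is at most $1$ on $t$, and so
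\[
\prod_{s_i<1}s_i\ge\prod_{s_i<1}\alpha_i(t)\ge\delta(t)^{-1}\,.
\]
Thus $\prod_{s_i\ge1}s_i\le\delta(t)\prod_is_i=\delta(t)(cR)^N\det a$, as required.
\end{proof}

\section{Distribution of square divisors of relative invariants}

\subsection{$\ZZ_p$-equivalence}

In this subsection $f$ is a single admissible invariant, which we may take to be primitive. A cocharacter $\lambda$ gives gradings $V=\bigoplus V_j$ and $\g=\bigoplus\g_j$, where $\lambda(t)$ acts in degree $j$ by $t^j$. From now on $x_j$ denotes the component of $x$ in $V_j$. If $\chi(\lambda(t))=t^2$, then every monomial of $f$ has weight two in graded coordinates. In particular, $f$ vanishes on $V_0$.

Call a point $b\in V_0$ over a field \emph{$\lambda$-good} if
\[
df_b\ne0\qquad\text{and}\qquad \g b+V_0=\ker df_b\,.
\]
The inclusion $\g b+V_0\subseteq\ker df_b$ always holds, so this is an open condition of bounded complexity. The form $df_b$ vanishes on $V_j$ for $j\ne2$. Hence at a good point
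\begin{equation}\label{good}
\g_jb=V_j\quad\text{for }j\ne0,2\,,\qquad \g_2b=V_2\cap\ker df_b\,.
\end{equation}

\begin{lem}\label{spread}
There is a closed subscheme $Y\subset V_\ZZ$, with $Y_\QQ$ of codimension at least two, for which the following holds. For each large $p$ there is a set $\Lambda_p$ of $O(1)$ cocharacters of $G$ over $\ZZ_p$, having weights $O(1)$ on $V$ and satisfying $\chi(\lambda(t))=t^2$, such that every zero of $f$ in $\FF_p^N\setminus Y(\FF_p)$ is $G(\FF_p)$-equivalent to a $\lambda$-good point for some $\lambda\in\Lambda_p$.
\end{lem}

\begin{proof}
Let $\lambda$ satisfy \eqref{adm} over a regular extension $F$ of $\QQ(D)$, which we may take to be finitely generated. We first show that $\eta$ is $\lambda$-good. We have $df_\eta\ne0$ because $f$ is irreducible. Over $\overline F$, the cocharacter $\lambda$ is conjugate to one defined over $\overline\QQ$, with fixed space $V_0'$, say. The image of the action map $G\times V_0'\to D$ contains $\eta$, so the map is dominant onto the geometric component of $D$ through $\eta$. By generic smoothness it is smooth above $\eta$. This gives $\g\eta+V_0=\ker df_\eta$.

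Choose a smooth affine scheme $\mathcal S$ over $\ZZ$ with function field $F$. After shrinking it, $\eta$ and $\lambda$ are defined over $\mathcal S$, they satisfy \eqref{adm}, and $\eta$ is $\lambda$-good at every point. Since $F/\QQ(D)$ is regular, the generic fibre of $\eta\colon\mathcal S\to D_\ZZ$ is geometrically irreducible. The same is then true of all fibres above a dense open subscheme of $D_\ZZ$. Let $Y$ be its complement in $D_\ZZ$.

For large $p$, every zero of $f$ in $\FF_p^N\setminus Y(\FF_p)$ lifts to $\mathcal S(\FF_p)$ by the Lang--Weil estimates, and then to $\mathcal S(\ZZ_p)$ by smoothness. So it is good for a cocharacter over $\ZZ_p$ with the same weights as $\lambda$. Every cocharacter over $\ZZ_p$ is $K_p$-conjugate into a fixed maximal split torus \cite[XXVI.6.16]{SGA}. This torus acts faithfully on $V$, so it has only $O(1)$ cocharacters with bounded weights.
\end{proof}

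Fix a large prime $p$ and $\lambda\in\Lambda_p$, and let a bar denote reduction mod $p$. Define subsets of $\ZZ_p^N$ by
\begin{align*}
E_\lambda&=\{x:\ p^2\mid f(x),\ \bar x\text{ is $G(\FF_p)$-equivalent to a $\lambda$-good point}\}\,,\\
C_\lambda^+&=\{x:\ \bar x_0\text{ is $\lambda$-good},\ p^{j}\mid x_j\text{ for all }j>0\}\,,\\
C_\lambda^-&=\{x:\ \bar x_0\text{ is $\lambda$-good},\ p^{-j}\mid x_j\text{ for all }j<0\}\,.
\end{align*}
The first set is $K_p$-invariant. Put $\sigma^\pm=\sum_{j>0}j\rk V_{\pm j}$. Then
\begin{equation}\label{flip}
\lambda(p)^{-1}C^+_\lambda=C^-_\lambda\,,\qquad |\det\lambda(p)^{-1}|_p=p^{\sigma^+-\sigma^-}\,.
\end{equation}
The next lemma measures the part of a $\ZZ_p$-equivalence class that lies in $C_\lambda^\pm$. The factor $p^2$ in the first bound is the source of the saving in Theorem \ref{uniform}.

\begin{lem}\label{local}
For large $p$ we have
\begin{enumerate}[(a)]
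\item $\nu_p\{k:\ kx\in C_\lambda^+\}\gg p^{2-\sigma^+}$ for every $x\in E_\lambda$;
\item $\nu_p\{k:\ kx\in C_\lambda^-\}\ll p^{-\sigma^-}$ for every $x\in\ZZ_p^N$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The reduction map $K_p\to G(\FF_p)$ is onto, so we may assume that $b=\bar x$ is $\lambda$-good. Choose $e\in V_2(\ZZ_p)$ with $df_b(\bar e)\ne0$, and a graded complement $W$ to $\ZZ_pe$ in $V_{>0}(\ZZ_p)$. Write vectors as $u+w+se$ with $u\in V_{\le0}$ and $w\in W$, so that
\[
f(u+w+se)=f(u+w)+s\,P(u+w+se)
\]
for a polynomial $P$ with $P(b)=df_b(\bar e)\neq0$.

Suppose that $p^j\mid w_j$ for all $j>0$. In each monomial of $f(u+w)$ the variables of $w$ have total weight at least two, so $p^2\mid f(u+w)$. If in addition $P$ is a unit and $p^2\mid f$ at $u+w+se$, it follows that $p^2\mid s$.

Let $\varphi(k)$ be the $W$-component of $kx$. Let $S$ be the set of zeros $\bar k$ of $\varphi$ mod $p$ at which $d\varphi$ is surjective, $(\bar kb)_0$ is $\lambda$-good, and $P(\bar kb)\ne0$. By \eqref{good} the identity lies in $S$. For all $k\in K_p$ we have $p^2\mid f(kx)$. So the previous paragraph shows that $kx\in C^+_\lambda$ whenever $\bar k\in S$ and $p^j\mid\varphi(k)_j$ for all $j$. Since $\sum_jj\rk W_j=\sigma^+-2$, the claim follows from Lemma \ref{hensel}.

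(b) Now let $\varphi(k)$ be the projection of $kx$ to $V_{<0}$. Let $S$ be the set of zeros $\bar k$ of $\varphi$ mod $p$ such that $z=\bar k\bar x$ has $\lambda$-good component $z_0$. For such a point $z\in V_{\ge0}$, so for $\xi\in\g_j$ we have $\xi z\in\xi z_0+V_{>j}$. By \eqref{good}, $\g_jz_0=V_j$ for every $j<0$. Hence $d\varphi$ is surjective on $S$, and Lemma \ref{hensel} applies again.
\end{proof}

\subsection{$\QQ_p$-equivalence}

We now apply the elements $\lambda(p)^{-1}$ at all primes dividing $q$ simultaneously.

\begin{proof}[Proof of Theorem \ref{uniform}]
Let $Z$ be as in Section 2. Apply Lemma \ref{spread} to each factor of $f$. Let $Y$ be the union of the resulting subschemes, of the pairwise intersections of the hypersurfaces defined by the factors, and of the fibres of $V_\ZZ$ above the finitely many primes that are not large enough. Let $\Lambda_p$ be the disjoint union of the sets attached to the factors.

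If $p^2\mid f(x)$ and $\bar x\notin Y$, then $p^2$ divides one factor, so $x\in E_\lambda$ for some $\lambda\in\Lambda_p$. There are $O(q^\varepsilon)$ ways to choose $\lambda_p\in\Lambda_p$ for all $p\mid q$. It therefore suffices to fix one choice and to bound the number $\mathcal N$ of $x\in\ZZ^N\setminus Z$ with $|x|\le H$ and $x\in E_{\lambda_p}$ for all $p\mid q$. Let $E,C^+,C^-\subseteq\widehat\ZZ^N$ be the product sets whose factors at $p\mid q$ are $E_{\lambda_p},C^+_{\lambda_p},C^-_{\lambda_p}$, and whose other factors are $\ZZ_p^N$. Put $q_\pm=\prod_{p\mid q}p^{\sigma^\pm(\lambda_p)}$.

The elements $g\in G(\A)^1$ with $g_{\rm f}\in K$ and $g_\infty$ close to the identity give a fixed subset of $\mathcal X_2$ of positive measure. Each of them maps the points counted by $\mathcal N$ into $2HB\times E$. Hence
\begin{equation}\label{step1}
\mathcal N\ll M_2(2HB\times E)\,.
\end{equation}

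Since $M_\tau$ is $K$-invariant, an indicator function has the same integral as its average over $\prod_{p\mid q}K_p$. Therefore Lemma \ref{local} gives, for any bounded measurable $\Omega\subset\RR^N$ and any $\tau\geq 2$,
\begin{equation}\label{step2}
M_\tau(\Omega\times E)\ll q^{-2+\varepsilon}q_+\,M_\tau(\Omega\times C^+)\,,\qquad
M_\tau(\Omega\times C^-)\ll q^{\varepsilon}q_-^{-1}\,M_\tau(\Omega\times\widehat\ZZ^N)\,.
\end{equation}

Let $h_{\rm f}$ be the finite adele with components $\lambda_p(p)^{-1}$ at $p\mid q$ and $1$ elsewhere. There is a unique $a\in A_G$ with $h=(a,h_{\rm f})\in G(\A)^1$. By \eqref{flip},
\[
h_{\rm f}\,C^+=C^-\,,\qquad \det a=q_-/q_+\,.
\]
The weights of the $\lambda_p$ are bounded, so the matrices $q^ch_{\rm f}^{\pm1}$ are integral. A fixed rational character is a polynomial in the matrix entries and the inverse determinant, so its value at $a$ lies between $q^{-c}$ and $q^c$. Thus $a^{\pm1}$ has operator norm $O(q^c)$. It follows that $h\mathcal X_2\subseteq\mathcal X_\tau$ with $\tau=(2q)^c$. By the invariance of $dg$,
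\begin{equation}\label{step3}
M_2(2HB\times C^+)\le M_\tau(2HaB\times C^-)\,.
\end{equation}
Combining \eqref{step1}, \eqref{step2} and \eqref{step3} with Proposition \ref{mean}, we obtain
\[
\mathcal N\ll q^{-2+2\varepsilon}\,\frac{q_+}{q_-}\,H^N\det(a)\,(\log2q)^N\ll H^Nq^{-2+3\varepsilon}\,.\qedhere
\]
\end{proof}

\subsection{Square-free values}

Keep the subscheme $Y$ from the last proof. By construction, the gradient of $f$ mod $p$ does not vanish at zeros outside $Y$. Since $|Y(\FF_p)|\ll p^{N-2}$, this gives $\rho_f(p)\ll p^{-2}$, and so $\rho_f(q)\ll q^{-2+\varepsilon}$ for square-free $q$.

\begin{prop}\label{tail}
The number of $x\in\ZZ^N$ with $|x|\ll H$ such that $q^2\mid f(x)$ for some square-free $q>H^{1/2}$ is $O(H^{N-1/2+\varepsilon})$.
\end{prop}

\begin{proof}
Write $q=q_1q_2$, where $q_2$ is the product of those $p\mid q$ for which $x$ mod $p$ lies on $Y$. Points of $Z$ contribute $O(H^{N-1})$. The case $q_1>H^{1/2}$ is covered by summing Theorem \ref{uniform} over $q_1$, and the case $q_2>H^{1/2}$ by Lemma \ref{ekedahl}.

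Now fix $q_1,q_2\le H^{1/2}$, so that $q\le H$. There are $O(q^\varepsilon q_1^{N-1}q_2^{N-2})$ possible classes $b$ of $x$ mod $q$. For $x=b+qy$ the condition $q_1^2\mid f(x)$ reads
\[
f(b)/q_1+q_2\,df_b(y)\equiv0\pmod{q_1}\,.
\]
It places $y$ in a coset of a sublattice of $\ZZ^N$ of index $q_1$. The successive minima of this lattice are at least one, so the coset has $O(R^N/q_1+R^{N-1})$ points in a ball of radius $R\ge1$. Taking $R\asymp H/q$, we find that the pair $(q_1,q_2)$ contributes
\[
\ll q^\varepsilon\big(H^Nq^{-2}+H^{N-1}q_2^{-1}\big)\,.
\]
Summing over $q_1,q_2\le H^{1/2}$ with $q_1q_2>H^{1/2}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Replace the indicator of square-free $f(x)$ by the sum of $\mu(q)$ over $q\le H^{1/2}$ with $q^2\mid f(x)$. At a zero of $f$ the error is $O(H^{1/2})$. At any other point it is $O(H^\varepsilon)$, and it vanishes unless the point is counted in Proposition \ref{tail}. So the total error is $O(H^{N-1/2+\varepsilon})$.

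For $q\le H^{1/2}$, splitting into classes mod $q^2$ gives
\[
\#\{x\in\ZZ^N\cap H\mathcal B:\ q^2\mid f(x)\}=\rho_f(q)\big(\vol(\mathcal B)H^N+O(q^2H^{N-1})\big)\,.
\]
Since $\rho_f(q)\ll q^{-2+\varepsilon}$ for square-free $q$, summing the error terms and completing the series $\sum_q\mu(q)\rho_f(q)$ both cost $O(H^{N-1/2+\varepsilon})$. The series equals the product in the statement. This product converges absolutely, so it vanishes only if one of its factors does.
\end{proof}

\section{Applications}

It remains to find admissible invariants. We call $m$ the \emph{weight} of a cocharacter $\lambda$ if $\chi(\lambda(t))=t^m$. If $\lambda$ fixes a smooth point $x$ of $D$, then $m$ is also its weight on the normal line $V/\ker df_x$. A cocharacter of weight $\pm1$ suffices for \eqref{adm}, since we may replace it by a power.

\subsection{Determinants}

\begin{proof}[Proof of Corollary \ref{symcor}]
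The symmetric determinant is irreducible, and we saw in the introduction that it is admissible for the image of $\GL_n$. It remains to check \eqref{localsym} at all primes, including $p=2$. By MacWilliams \cite{Mac}, a uniform symmetric matrix over $\FF_p$ has corank $r$ with probability
\[
p^{-r(r+1)/2}\frac{\pi_n}{\pi_r\beta_{n-r}}\,.
\]
If $r=0$ the determinant is a unit, and if $r\ge2$ it is divisible by $p^2$. If $r=1$, the adjugate mod $p$ is symmetric of rank one, so it has a non-zero diagonal entry. Varying the corresponding diagonal entry of $X$ shows that $p^2\nmid\det X$ with conditional probability $1-1/p=\pi_1$. This proves \eqref{localsym}.

The local factor is $1+O(p^{-2})$ uniformly in $n$, and it tends to $(1-p^{-2})\prod_{i\ge1}(1-p^{-2i-1})$. This gives the limit.
\end{proof}

The group in the next example has no dense orbit, since it preserves the characteristic polynomial of $A$.

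\begin{cor}
The asymptotic formula of Theorem \ref{main} holds for the polynomial $f(A,v)=\det(v,Av,\ldots,A^{n-1}v)$ in the $n^2+n$ entries of a matrix $A$ and a vector $v$.
\end{cor}

\begin{proof}
This is a relative invariant of $\GL_n$ with character $\det$. Its irreducible factors have characters $\det^i$ and degree $ni\ge0$ in $v$, so all but one of them depend only on the characteristic polynomial of $A$. Such a factor would vanish at some complex companion matrix, where $f(A,e_1)=1$. Hence $f$ is irreducible.

At the generic zero, $A$ has distinct eigenvalues and the vectors $A^iv$ span a hyperplane, since these are non-empty open conditions on $D$. The hyperplane has a unique $A$-invariant complement, which is therefore defined over $\QQ(D)$. Scaling the complement fixes $(A,v)$ and has weight one.
\end{proof}

\begin{cor}
The asymptotic formula of Theorem \ref{main} holds for every non-constant integral semi-invariant without repeated factors of a Dynkin quiver, for any dimension vector.
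\end{cor}

\begin{proof}
Let $\eta$ be the generic zero of an irreducible factor. By Gabriel's theorem there are finitely many orbits, so the orbit of $\eta$ has codimension one. Its normal line is $\mathrm{Ext}^1(\eta,\eta)$. Decompose $\eta$ into indecomposables over $\QQ(D)$. These have no self-extensions, so the normal line is $\mathrm{Ext}^1(I,J)$ for two different summands $I$ and $J$. Scaling $I$ fixes $\eta$ and has weight $\pm1$.
\end{proof}

\subsection{Local-global problems}

\begin{cor}\label{lg}
Let $f$ be as in Theorem \ref{main}. For each $p$ let $U_p\subseteq\ZZ_p^N$ have boundary of measure zero, and suppose that for all large $p$ it contains every $x$ with $p^2\nmid f(x)$. Then the integer points lying in every $U_p$ have density $\prod_p\vol(U_p)$.
\end{cor}

\begin{proof}
The conditions at primes $p\le Q$ have the expected density by the Chinese remainder theorem. Each prime $Q<p\le H^{1/2}$ removes $O(H^N/p^2)$ points. The larger primes remove $o(H^N)$ points in total, by Proposition \ref{tail}. Let $H$ and then $Q$ tend to infinity.
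\end{proof}

This turns the local formulae of \cite{Kov} into global densities. As an illustration, call a non-singular symmetric integer matrix \emph{maximal} if the lattice with this Gram matrix has no proper integral overlattice.

\begin{cor}
For $n\ge2$ the maximal symmetric $n\times n$ integer matrices have density
\[
\prod_p\left(\frac{\pi_n}{\beta_n}+\frac{\pi_n}{p\,\beta_{n-1}}+\mathbf 1_{p>2}\,\frac{\pi_n}{2p^2(p+1)\beta_{n-2}}\right).
\]
\end{cor}

\begin{proof}
A matrix is maximal if and only if the $\QQ/\ZZ$-valued pairing on its cokernel has no non-zero isotropic element. This forces the $p$-part of the cokernel to be killed by $p$, and it holds at $p$ whenever that part has order at most $p$. For $p=2$ there is no other possibility, because $v\mapsto\langle v,v\rangle$ is then additive.

For odd $p$ the only other possibility is an anisotropic plane. By \cite[Theorem 1.1]{Kov}, summed over the classes of the unimodular block, it has probability $p^{-3}\pi_n/(\beta_{n-2}\,\alpha)$. Here $\alpha=2(p+1)/p$ is the density of the orthogonal group of an anisotropic plane over $\FF_p$. Now apply Corollary \ref{lg}.
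\end{proof}

\subsection{Prehomogeneous vector spaces}

In this subsection we prove Theorem \ref{pv}. Let $(G,V)$ be an irreducible prehomogeneous vector space over an algebraically closed field $\Bbbk$ of characteristic zero, with $G\subseteq\GL(V)$. Suppose it has a basic invariant $f$, of degree $d$. Then $G$ is reductive and contains the scalars, $V$ is a tensor product of representations of the simple factors of $G$, and $D$ is the only invariant hypersurface \cite[\S4]{SK}.

To treat all forms over $\QQ$ at once, we choose the cocharacter canonically. A \emph{symmetry} is a semilinear bijection of $V$, with respect to any automorphism of $\Bbbk$, that normalises $G$. A \emph{rule} consists of a dense open set $D^\circ$ of smooth points of $D$, together with a cocharacter $\lambda(x,T,B)$ of $T$ of weight two for every $x\in D^\circ$ and every Borel pair $T\subseteq B$ of the connected stabiliser $G_x^\circ$. We require $D^\circ$ to be stable, and $\lambda$ to be equivariant, under all symmetries.

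\begin{lem}\label{descent}
Suppose that $(G,V)$ is defined over $\QQ$ and has a rule over every $\Bbbk$. Then $f$ is admissible for $G$.
\end{lem}

\begin{proof}
The variety of Borel pairs of $G_\eta^\circ$ is homogeneous under a connected group, so its function field $F$ is a regular extension of $\QQ(D)$. Over $F$ there is a Borel pair $(T,B)$. Take $\Bbbk=\overline F$. The automorphisms of $\Bbbk$ act as symmetries, so $D^\circ$ is defined over $\QQ$ and contains $\eta$. The Galois group of $\Bbbk/F$ fixes $(\eta,T,B)$, so $\lambda(\eta,T,B)$ is defined over $F$.
\end{proof}

Next we deal with castling. Let $G_0$ act irreducibly on a space $W$ of dimension $n$, and let $n/2<m<n$. Let $G$ be the image of $G_0\times\GL_m$ acting on $V=\Hom(\Bbbk^m,W)$, and let $G'$ be the image of $G_0\times\GL_{n-m}$ acting on $V'=\Hom(\Bbbk^{n-m},W^*)$. A space that admits no such reduction $V\leadsto V'$ is called \emph{reduced}.

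\begin{lem}\label{castling}
If $(G',V')$ has a rule, then so does $(G,V)$.
\end{lem}

\begin{proof}
Outside closed sets of codimension at least two, $V$ and $V'$ are the frame bundles over the same Grassmannian $\mathrm{Gr}(m,W)=\mathrm{Gr}(n-m,W^*)$. Their invariant hypersurfaces are the preimages of one divisor. The stabiliser of a point in either bundle maps isomorphically onto the stabiliser of the corresponding subspace in the image of $G_0$ in $\mathrm{PGL}(W)$, and this identifies the actions on the normal lines. A rule for $V'$ is $G'$-equivariant, so it descends to the Grassmannian and pulls back to $V$.

It remains to check equivariance. Since $m\nmid n$, the space $W$ has no tensor factor of dimension $m$. Hence every symmetry of $V$ normalises the factor $\SL_m$, and is a tensor product of semilinear maps of $\Bbbk^m$ and $W$. The dual of the second map gives a symmetry of $V'$ with the same action on the Grassmannian.
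\end{proof}

We use the following form of the classification \cite[\S7]{SK}. A reduced irreducible prehomogeneous vector space with a basic invariant is one of the following.
\begin{enumerate}[(i)]
\item The space $\Hom(\Bbbk^m,W)$ under $G_0\times\GL_m$, where $\dim W=m$ and $G_0\subsetneq\SL(W)$.
\item The space $\Hom(\Bbbk^3,\Bbbk^{2n})$ under $\Gm\times\SO_3\times\Spg_{2n}$, where $n\ge2$. Here $d=4$.
\item A space in Table \ref{tab}.
\item One of seven spaces obtained from those in the table by restricting a factor along $\Spin_7\subset\SO_8$, $\Spin_9\subset\SO_{16}$, $G_2\subset\SO_7$ or $\Spin_{11}\subset\Spin_{12}$.
\end{enumerate}

The spaces in (iii) are of parabolic type in the sense of Rubenthaler \cite{Rub}. This means that a fundamental coweight $\omega$ grades a simple Lie algebra $\mathfrak s=\bigoplus\mathfrak s_i$, and that $\g=\mathfrak s_0$ and $V=\mathfrak s_1$. We number the nodes as in Bourbaki, and normalise the invariant form on $\mathfrak s$ so that long roots have squared length $2$. The numbers $(\omega,\omega)$ are read off from the inverse Cartan matrices. In the table, representations are denoted by their dimensions, and $n\ge2m$ where both letters occur.

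\begin{table}[ht]
\begin{tabular}{llll|llll}
$\mathfrak s$, node & $V$ & $d$ & $(\omega,\omega)$ & $\mathfrak s$, node & $V$ & $d$ & $(\omega,\omega)$\\ \hline
$A_{2n-1},\,n$ & $n\otimes n$ & $n$ & $n/2$ & $E_7,\,2$ & $\wedge^3 7$ & $7$ & $7/2$\\
$C_n,\,n$ & $\Sym^2 n$ & $n$ & $n/2$ & $E_7,\,3$ & $\wedge^2 6\otimes2$ & $12$ & $6$\\
$D_{2n},\,2n$ & $\wedge^2(2n)$ & $n$ & $n/2$ & $E_7,\,5$ & $\wedge^2 5\otimes3$ & $15$ & $15/2$\\
$\mathfrak{so}_{n+2m},\,m$ & $n\otimes m$ & $2m$ & $m$ & $E_7,\,6$ $(*)$ & $16\otimes2$ & $4$ & $4$\\
$C_{n+2m},\,2m$ $(*)$ & $2n\otimes2m$ & $2m$ & $4m$ & $E_7,\,7$ & $27$ & $3$ & $3/2$\\
$G_2,\,2$ & $\Sym^3 2$ & $4$ & $2$ & $E_8,\,1$ & $64$ & $8$ & $4$\\
$F_4,\,1$ & $14$ & $4$ & $2$ & $E_8,\,2$ & $\wedge^3 8$ & $16$ & $8$\\
$F_4,\,2$ & $\Sym^2 3\otimes2$ & $12$ & $6$ & $E_8,\,5$ & $\wedge^2 5\otimes4$ & $40$ & $20$\\
$E_6,\,2$ & $\wedge^3 6$ & $4$ & $2$ & $E_8,\,6$ $(*)$ & $16\otimes3$ & $12$ & $12$\\
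$E_6,\,4$ & $3\otimes3\otimes2$ & $12$ & $6$ & $E_8,\,7$ & $27\otimes2$ & $12$ & $6$\\
$E_7,\,1$ & $32$ & $4$ & $2$ & $E_8,\,8$ & $56$ & $4$ & $2$
\end{tabular}
\medskip
\caption{Reduced spaces of parabolic type. We have $d=2(\omega,\omega)$ except in the cases marked $(*)$.}\label{tab}
\end{table}

\begin{lem}\label{graded}
Every space in Table \ref{tab} has a rule.
\end{lem}

\begin{proof}
We use two facts due to Vinberg; see \cite[Chapter X]{Kna}. The group $G$ has finitely many orbits on $\mathfrak s_1$, and every $x\in\mathfrak s_1$ belongs to an $\mathfrak{sl}_2$-triple $(x,h_x,y)$ with $h_x\in\mathfrak s_0$ and $y\in\mathfrak s_{-1}$. For $x=0$ we take the zero triple. Let $D^\circ$ be the dense orbit in $D$.

Put $h=2\omega$ and $\ell_x=h-h_x$. The element $\ell_x$ kills $x$ and is semisimple with integer eigenvalues, so it is the derivative of a cocharacter of $G_x$. Denote the weight of this cocharacter by $w(x)$. For $\xi\in\g$ with $[\xi,x]=0$ we have $(h_x,\xi)=([x,y],\xi)=0$, and so
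\begin{equation}\label{proj}
(\ell_x,\xi)=(h,\xi)\,.
\end{equation}
The centre of $\g$ is spanned by $h$, and $d\chi(h)=2d$. Hence $d\chi=2d\,(h,\cdot)/(h,h)$, which gives
\begin{equation}\label{weight}
w(x)=2d\,\frac{(\ell_x,\ell_x)}{(h,h)}=2d\left(1-\frac{(h_x,h_x)}{(h,h)}\right).
\end{equation}

Let $x\in D^\circ$, and let $T$ be a maximal torus of $G_x$. By \eqref{proj} and the conjugacy of maximal tori, the orthogonal projection of $h$ to $\mathrm{Lie}\,T$ is the derivative of a cocharacter of weight $w(x)$. This construction is equivariant under symmetries. Indeed, $h$ acts on $V$ as the scalar $2$, the number $(h,h)$ is rational, and on each simple ideal of $\g$ the form is a rational multiple of the Killing form of that ideal. Two isomorphic ideals occur in the table only when $\mathfrak s$ is simply laced, and then their multiples agree. So we have a rule once we show that $w(x)=2$.

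The normal line at $x$ is $V/[\g,x]$. It is represented by a vector killed by $\ad y$, on which $h_x$ has a non-positive eigenvalue. Hence $w(x)\ge2$. On the other hand, $w(x)$ is an eigenvalue of $\ad\ell_x$, so it is the value of a root at $\ell_x$. The Cauchy--Schwarz inequality and \eqref{weight} give
\[
w(x)^2\le2(\ell_x,\ell_x)=w(x)\,\frac{4(\omega,\omega)}{d}\,.
\]
Thus $w(x)=2$ in all cases not marked $(*)$.

In the marked cases it is enough to find any $z\in V$ with $w(z)=2$. Such a point is fixed by a cocharacter of non-zero weight, so it lies in $D$, the closure of the orbit of $x$. Decomposing $\mathfrak s$ under a triple shows that $\tr(\ad h_z)^2=\sum_{i\ge1}2i\rk\big((\ad z)^i\big)$. Ranks do not increase under specialisation, so $(h_z,h_z)\le(h_x,h_x)$. Then $w(x)\le w(z)=2$ by \eqref{weight}.

For $C_{n+2m}$ take an injective map $z\colon\Bbbk^{2m}\to\Bbbk^{2n}$ that pulls the symplectic form back to a form of rank $2m-2$. In the standard representation of $\mathfrak s$ it has $2m-2$ Jordan blocks of size three, four of size two, and no other non-trivial blocks. There $\tr h_z^2=16m-8$ and $\tr h^2=16m$, so $w(z)=2$.

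For $E_7$ and $E_8$ the roots in $V$ are indexed by pairs $(I,i)$. Here $I$ is an even subset of $\{1,\ldots,5\}$, labelling a half-spin weight, and $i\le2$ or $i\le3$ respectively. The inner product of $(I,i)$ and $(J,j)$ is
\[
2-\tfrac12|I\mathbin{\triangle}J|-\mathbf 1_{i\ne j}\,.
\]
It follows that
\[
(2345,1),\ (12,2),\ (\emptyset,1),\ (45,2)
\]
is a simple system of type $A_2+2A_1$ in $E_7$, and that
\[
(2345,1),\ (\emptyset,2),\ (1345,3),\ (12,1),\ (1245,2),\ (24,3)
\]
is a simple system of type $A_4+2A_1$ in $E_8$. Let $z$ be the sum of the corresponding root vectors. A component $A_{r-1}$ contributes $(r^3-r)/3$ to $(h_z,h_z)$, which therefore equals $12$ and $44$ respectively. Since $(h,h)$ equals $16$ and $48$, formula \eqref{weight} gives $w(z)=2$ in both cases.
\end{proof}

\begin{lem}\label{rest}
The spaces in \textup{(i)} and \textup{(ii)} have rules.
\end{lem}

\begin{proof}
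In case (i), $f$ is the determinant, and every symmetry normalises $\GL_m$ because $G_0\ne\SL(W)$. Let $D^\circ$ be the set of maps of corank one. The group $G_x\cap\GL_m$ is normal in $G_x$ and isomorphic to $\Gm\ltimes\mathbb G_a^{m-1}$. Each maximal torus of $G_x$ meets it in a one-dimensional torus, which the determinant maps isomorphically to $\Gm$. We take the unique cocharacter of this torus of weight two.

In case (ii), a map $x$ pulls the symplectic form back to an alternating form on $\Bbbk^3$, which we regard as a vector, and $f(x)$ is the norm of this vector. Let $D^\circ$ be the set of injective $x$ for which the vector is non-zero and isotropic. This is a single orbit by Witt's theorem.

Choose a basis $e_1,e_2,e_3$ in which the quadratic form is $y_1y_3+y_2^2$ and $e_1$ spans the kernel of the alternating form. Give these vectors the weights $\frac32,\frac12,-\frac12$, and give their images under $x$ the same weights. The vectors $xe_2,xe_3$ span a hyperbolic plane orthogonal to $xe_1$. Complete $xe_1$ to a second hyperbolic plane, orthogonal to the first, by a vector of weight $-\frac32$. Split the orthogonal complement of the two planes into Lagrangians of weights $\pm\frac12$. This defines a semisimple element of $\g$ with integer eigenvalues on $V$, hence a cocharacter of $G$, and it fixes $x$. Its trace on $V$ is $-3n$. Since $\chi^{6n}=\det^4$, it has weight $-2$, and its inverse has weight two.

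The image of $G_x$ in $\SO_3$ lies in a Borel subgroup. Up to a finite group, the kernel is the pointwise stabiliser of $x(\Bbbk^3)$ in $\Spg_{2n}$. So the reductive quotient of $G_x^\circ$ is isogenous to $\Gm\times\Spg_{2n-4}$. Given a Borel pair, a cocharacter of $T$ is thus determined by its weight and its pairings with the simple roots. A Dynkin diagram of type $C$ has no non-trivial automorphisms, so prescribing these numbers to be those of the cocharacter just constructed gives a rule.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pv}]
We first enlarge the group to remove case (iv). Work over $\overline\QQ$, and consider the simple factors $\Spin_7$, $\Spin_9$, $G_2$, $\Spin_{11}$ that act on tensor factors of dimensions $8$, $16$, $7$, $32$ respectively. Replace each by the identity component of the stabiliser of its basic invariant on that tensor factor. The new factors are $\SO_8$, $\SO_{16}$, $\SO_7$ and the half-spin image of $\Spin_{12}$; see \cite[\S5]{SK}. This construction is canonical, so the resulting reductive group $G^+\supseteq G$ is defined over $\QQ$.

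The replacement commutes with castling. It carries a reduced space of type (iv) to one of type (iii), and keeps the others within types (i)--(iii). Hence $(G^+,V)$ reduces to a space of one of these three types. In particular it has an invariant hypersurface, which is $G$-invariant and so equals $D$. Thus $f$ is also the basic invariant of $G^+$. By Lemmas \ref{graded}, \ref{rest} and \ref{castling}, the space $(G^+,V)$ has a rule over every $\Bbbk$. By Lemma \ref{descent}, $f$ is admissible for $G^+$.
\end{proof}

\end{document}
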